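\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\Tr{\mathrm{Tr}}
\def\End{\mathrm{End}}
\def\ot{\otimes}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\ve{\varepsilon}
\def\de{\delta}
\def\XX{\mathcal{X}}
\def\DD{\mathcal{D}}
\def\PP{\mathcal{P}}
\def\CC{\mathcal{C}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\numberwithin{equation}{section}

\begin{document}

\title{Hecke symmetries related to real quadratic units}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every odd $r\ge 3$ we construct infinitely many Hecke symmetries of rank $r$ whose quantum trace is a multiple of the usual trace. The number $q^2$ is a real quadratic unit, and the matrix entries are finite sums of special values of the quantum dilogarithm. These symmetries cannot be glued from smaller ones, and they belong to no family in which $q$ varies. In rank 3 we also build self-adjoint symmetries of this kind from systems of $N^2$ equiangular lines in $\C^N$. The case $N=7$ shows that $SU_q(3)$, $q=1+\sqrt2$, is monoidally equivalent to a compact quantum group of Kac type, whose dual has property (T).
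\end{abstract}

{\bf AMS Mathematics Subject Classification, 2020:} 16T25, 81R50, 46L67

\section{Introduction}

Let $V=\C^N$. An operator $R$ on $V\ot V$ is a {\it Hecke symmetry} if
$$
R_1R_2R_1=R_2R_1R_2,\qquad (qI-R)(q^{-1}I+R)=0,
$$
where $R_i$ acts in the factors $i$ and $i+1$. We write $k_q=(q^k-q^{-k})/(q-q^{-1})$. The skew-symmetrizers are the idempotents
\be
A^{(1)}=I,\qquad A^{(k)}=\frac1{k_q}\,A^{(k-1)}\bigl(q^{k-1}I-(k-1)_qR_{k-1}\bigr)A^{(k-1)},
\label{skew}
\ee
and $R$ has {\it rank} $r$ if $\dim\mathrm{Im}\,A^{(r)}=1$ and $A^{(r+1)}=0$. We call $R$ {\it skew-invertible} if the map $X\mapsto\Tr_{(2)}(R_{12}X_2)$ is a bijection of $\End\,V$. The preimage $C$ of $I$ under this map defines the quantum trace $\Tr_RX=\Tr(CX)$.

A skew-invertible Hecke symmetry of rank $r$ gives a quantum analog of $GL_r$, together with a Reflection Equation algebra and a quantum determinant. Gurevich, Petrova and Saponov \cite{GPS1} proved a Capelli identity for every such symmetry. The scope of this theory depends on which Hecke symmetries exist, a question going back to \cite{G}.

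Let $q$ not be a root of unity. For $N=r$ one has the Drinfeld-Jimbo symmetry and its twists, among them the Cremmer-Gervais symmetry \cite{ESS}. For $N>r$, Gurevich \cite{G} described the symmetries of rank 2 and reached higher ranks by gluing symmetries of ranks 1 and 2. As far as we know, all the examples of rank $r\ge3$ in the literature come from these two sources, up to twisting. They occur in families in which $q$ varies.

A related question arises for compact quantum groups. For suitable $q$, the quantum group $SU_q(2)$ is monoidally equivalent to one of Kac type \cite{BDV}. For $SU_q(n)$ with $n\ge 3$ and $0<q\ne1$, the unitary fiber functors preserving the classical dimension are classified in \cite{NY}. We know of no earlier example of a monoidal equivalence of such a quantum group with one of Kac type. By a theorem of Arano \cite{Ar}, an example for $n=3$ would give a discrete quantum group with property (T).

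In this paper we construct Hecke symmetries of a new kind in every odd rank $r\ge3$. They satisfy
\be
N=r_q,\qquad \Tr_{(1)}R=\Tr_{(2)}R=q^rI.
\label{kac}
\ee
Thus the quantum dimension of $V$ equals its dimension, although $q$ is real and greater than 1. We also obtain a monoidal equivalence of $SU_q(3)$ with a quantum group of Kac type.

The paper is organized as follows. In section 2 we define the operators $R$ and state the main results. Theorem \ref{th:1} says that they are Hecke symmetries, and Theorem \ref{th:2} separates them from the known ones. These theorems are proved in sections 3 and 4. In section 5 we treat self-adjoint symmetries of rank 3 and compare the construction with earlier work.

\section{Finite quantum dilogarithm and Hecke symmetries}

Fix an odd integer $r\ge3$ and an integer $t\ge3$. Define $\ve>1$ by $\ve+\ve^{-1}=t$ and put
$$
q=\ve^{1/2},\qquad \eta=\ve^r,\qquad N=r_q=\sum_{|k|<r/2}\ve^k,\qquad \Lambda=\Z+\ve\Z,\qquad e(z)=e^{2\pi iz}.
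$$
The number $N$ is a polynomial in $t$ with integer coefficients. For $r=3$ it equals $t+1$.

Let $\varphi$ be Faddeev's quantum dilogarithm with periods $1$ and $\ve$.\footnote{In the notation of \cite{FKV}, $\varphi(z)=1/e_b\bigl(i(z-(\ve-1)/2)/b\bigr)$ with $b=\sqrt\ve$.} We use only the following standard properties \cite{FKV}. The function $\varphi$ is meromorphic, its zeros and poles lie in $\Lambda\setminus\{0\}$, and $\varphi(z)\to1$ as $\mathrm{Im}\,z\to+\infty$, uniformly in vertical strips. Moreover,
\begin{gather}
\varphi(z+\ve)=(1-e(z))\,\varphi(z),\qquad \varphi(z)=(1-e(z/\ve))\,\varphi(z-1),\label{fe}\\
\varphi(z)\,\varphi(\ve-1-z)=\mathrm{const}\cdot e\Bigl(\frac{z(z+1-\ve)}{2\ve}\Bigr).\label{refl}
\end{gather}

For $z\in\C^r$, with indices taken modulo $r$, put $n_k(z)=z_{k+1}-z_k/\ve$. We call $z$ a {\it closed chain} if all $n_k(z)$ are integers. Closed chains are real, and $z\mapsto n(z)$ identifies them with $\Z^r$. Let $\mu_k$ be the closed chain with $-1$ in position $k$, $\ve$ in position $k+1$, and zeros elsewhere. Let $\sigma$ be the cyclic shift of coordinates. The vectors $n(\mu_k)$ are the columns of the matrix $t-\sigma-\sigma^{-1}$. Hence the quotient of the group of closed chains by $\mu_1,\dots,\mu_r$ is the finite group
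$$
G\cong\Z^r/(t-\sigma-\sigma^{-1})\Z^r\cong\Lambda/(\eta-1)\Lambda,
$$
on which $\sigma$ acts as multiplication by $\ve$. For $x,y\in\C^r$ we set
$$
B(x,y)=e\Bigl(\frac1\ve\sum_kx_ky_k\Bigr),\quad
\Gamma(x)=e\Bigl(\frac1{2\ve}\sum_kx_k(x_k+1-\ve)\Bigr),\quad
\Phi(x)=\prod_k\frac{\varphi(x_k)}{\varphi(0)}.
$$
Then $\Gamma(x+y)=\Gamma(x)\Gamma(y)B(x,y)$, $\Gamma(\mu_k)=1$ and $B(x,\mu_k)=e(n_k(x))$. So $B$ and $\Gamma$ descend to $G$. The bicharacter $B$ is nondegenerate on $G$, because
$$
B(x,y)=e\bigl(n(x)^T(t-\sigma-\sigma^{-1})^{-1}n(y)\bigr).
$$

Suppose that one coordinate of a closed chain $z$ lies in $\Lambda$. Then all of them do, and $z=0$ in $G$. Indeed, using $\mu_r$ and $\mu_1$ we can make $z_1=0$. Then $z_2$ is an integer and is removed by $\mu_2$, and so on, until only $z_r\in\Z\cap\ve\Z=\{0\}$ is left.

Consequently $\Phi(x)$ is finite and nonzero when $x\ne0$ in $G$. By (\ref{fe}) this value does not change when $\mu_k$ is added to $x$. We define a nowhere vanishing function on $G$ by
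$$
E(x)=\Phi(x)\quad(x\ne0),\qquad E(0)=\eta.
$$
The functions $B$, $\Gamma$ and $E$ are $\sigma$-invariant.

Now let $P=(\sigma-1)G$. Since $(\eta-1)/(\ve-1)$ is $N$ times a unit, $P\cong\Lambda/N\Lambda$. The subgroups $P$ and $\ker(\sigma-1)$ are the annihilators of each other with respect to $B$. Therefore the formula
$$
h\bigl(p,(\sigma-1)u\bigr)=B(p,u),\qquad p\in P,\ u\in G,
$$
defines a nondegenerate $\sigma$-invariant bicharacter on $P$. It satisfies
\be
h(p',p)=h(p,-\sigma p'),\qquad \Gamma(p)=h(p,p)^{-1}.
\label{h}
\ee
To see this, let $p=(\sigma-1)u$ and $p'=(\sigma-1)u'$. Then
$$
B(p',u)=B(u',-\sigma^{-1}p)=B(p,-\sigma u'),\qquad
\Gamma(p)=\frac{\Gamma(u)\Gamma(-u)}{B(\sigma u,u)}=\frac{B(u,u)}{B(\sigma u,u)}.
$$

\begin{definition}\rm
The pair $(r,t)$ is {\it admissible} if $N$ is coprime to $t^2-4$ and the congruence $\de^2-t\de+1\equiv0\pmod N$ has a solution $\de$.
\end{definition}

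For an admissible pair, $\de^2-1$ is invertible modulo $N$. Hence $P$ is the sum of two cyclic groups of order $N$, on which $\sigma$ acts as $\de$ and as $\de^{-1}$. By $\sigma$-invariance $h$ is trivial on each of them. So we can choose their generators $g_+$ and $g_-$ with $h(g_-,g_+)=\zeta^{-1}$, where $\zeta=e(1/N)$. By (\ref{h}),
\be
h(p,p')=\zeta^{\de ij'-ji'}\qquad\mbox{for}\quad p=ig_++jg_-,\quad p'=i'g_++j'g_-.
\label{hij}
\ee
Let $V$ have the basis $e_k$, $k\in\Z/N$. We define operators on $V\ot V$ by
\be
W(ig_++jg_-)\,e_k\ot e_l=\zeta^{j(l-\de k-i)}\,e_{k+i}\ot e_{l-i},\qquad
R=\frac1{Nq^r}\sum_{p\in P}E(p)\,W(p).
\label{R}
\ee

\begin{theorem}\label{th:1}
For every admissible pair $(r,t)$ the operator {\rm(\ref{R})} is a skew-invertible Hecke symmetry of rank $r$ satisfying {\rm(\ref{kac})}. For every odd $r\ge3$ there are infinitely many $t$ such that $(r,t)$ is admissible.
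\end{theorem}

For $r=3$ we get every $N>1$ whose prime factors are all congruent to 1 modulo 3. The value $t=3$ gives a symmetry of rank 5 with $N=11$ and one of rank 7 with $N=29$.

\begin{theorem}\label{th:2}
Let $R$ be as in Theorem {\rm\ref{th:1}}.

{\rm(i)} If a subspace $U\subset V$ satisfies $R(V\ot U)\subset U\ot V$ or $R(U\ot V)\subset V\ot U$, then $U=0$ or $U=V$.

{\rm(ii)} If $R'$ is a Hecke symmetry on $V\ot V$ with parameter $q'$, and $(R',q')$ is sufficiently close to $(R,q)$, then $q'=q$.
\end{theorem}

Each summand of a glued symmetry satisfies one of the conditions in (i). So $R$ is not obtained by gluing. By (ii) it is not a member of any continuous family with varying $q$.

\begin{remark}\rm
For these symmetries $C=q^{-r}I$. The square of the antipode of the Hopf algebra associated with $R$ is conjugation by $C$, so this antipode is involutive. Nevertheless, by \cite{H} the comodule category is equivalent to that of the standard $GL_q(r)$. In the notation of \cite{GPS1}, the Capelli identity for $R$ holds with the usual trace:
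$$
\Tr\bigl(A^{(r)}L_{\overline1}(L_{\overline2}+qI)\cdots(L_{\overline r}+q^{r-1}(r-1)_qI)\bigr)=q^{r(r-1)}\,{\det}_RM\,{\det}_{R^{-1}}D.
$$
\end{remark}

Our last main result concerns the unitary case. Recall that $SU_q(3)\cong SU_{1/q}(3)$.

\begin{theorem}\label{th:3}
For $q=1+\sqrt2$ there is a real symmetric Hecke symmetry of rank $3$ on $\C^7\ot\C^7$ satisfying {\rm(\ref{kac})}. The quantum group $SU_q(3)$ is monoidally equivalent to a compact quantum group of Kac type with a fundamental representation of dimension $7$. The discrete dual of the latter has property {\rm(T)}.
\end{theorem}

The proof is given in section 5 and does not use the quantum dilogarithm.

\section{Proof of Theorem \ref{th:1}}

Put $E^-(x)=E(x)$ for $x\ne0$ and $E^-(0)=1$. The proof rests on a finite form of the pentagon identity. Identities of this kind, and their derivation by residues, are due to Radchenko and Wheeler \cite{RW}. We claim no novelty for the next proposition, but we prove it in the form we need.

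\begin{proposition}\label{pr}
For all $x\in G$ we have $E^-(x)E(-x)=\eta\,\Gamma(x)$. If $u,v\in G$ are not both zero, then
\be
\sum_{x\in G}B(x,u)\,\frac{E(x+v)}{E^-(x)}=(1-\eta^{-1})\,\frac{E(u)E(v)}{E^-(u+v)}.
\label{pent}
\ee
\end{proposition}

\noindent{\it Step 1: open chains.} Call $z\in\C^r$ an {\it open chain} if $n_1(z),\dots,n_{r-1}(z)$ are integers. Let $\XX$ be the quotient of the group of open chains by $\mu_1,\dots,\mu_{r-1}$. The matrix $\|n_j(\mu_k)\|_{j,k<r}$ is tridiagonal, with determinant
$$
c=(\eta-\eta^{-1})/(\ve-\ve^{-1}).
$$
So $\XX$ has $c$ components. The homomorphism $w(z)=\sum_{k=1}^r\ve^{r-k}z_k$ is a global coordinate on each of them.

The functions $B$, $\Gamma$ and $\Phi$ descend to $\XX$, the last one as a meromorphic function. If $y$ lies in the component of zero, then $y_k=\ve^{1-k}w(y)/c$ and
\be
B(x,y)=e\bigl(w(x)w(y)/(c\eta)\bigr).
\label{Bw}
\ee
For general $y$ the two sides differ by a factor of modulus 1.

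Introduce
$$
a=(\ve,0,\dots,0),\quad b=(0,\dots,0,1),\quad d=a-b=\mu_r,\quad \PP=\Z_{\ge0}\,a+\Z_{\ge0}\,b,
$$
and the characters $X(x)=B(x,a)=e(x_1)$ and $Y(x)=B(x,b)=e(x_r/\ve)$. Then $w(a)=\eta$, $w(b)=1$, $X(b)=Y(a)=1$ and $X(a)=Y(b)^{-1}=e(\ve)$. By (\ref{fe}),
\be
\Phi(x+a)=(1-X(x))\,\Phi(x),\qquad \Phi(x)=(1-Y(x))\,\Phi(x-b).
\label{ab}
\ee

Zeros and poles of $\Phi$ can occur only at chains with coordinates in $\Lambda$. The elimination used in section 2 shows that these chains form the subgroup $\Z a+\Z b$ of $\XX$. Since $\Phi(0)=1$, it follows from (\ref{ab}) that $\Phi$ has simple zeros at $a+\PP$, simple poles at $-b-\PP$, and no others. Also $\Phi(x+d)=\Phi(x)(1-X(x))/(1-Y(x))$, whence
$$
\Phi(kd)=1\quad(k\le0),\qquad \Phi(kd)=\eta\quad(k\ge1).
$$

The chain $(\ve-1,\dots,\ve-1)$ equals $d$ in $\XX$. So (\ref{refl}) gives
\be
\Phi(x)\,\Phi(d-x)=\eta\,\Gamma(x).
\label{refl2}
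\ee
The closed chains form the discrete subgroup $\DD=\{X=Y\}$ of $\XX$, and $G=\DD/\Z d$. Thus (\ref{refl2}) proves the first claim of the proposition.

It also gives the asymptotics we need. Uniformly in vertical strips, the ratio $\Phi(x+v)/\Phi(x)$ tends to 1 as $\mathrm{Im}\,w(x)\to+\infty$, and is asymptotic to $\mathrm{const}\cdot B(x,v)$ as $\mathrm{Im}\,w(x)\to-\infty$.

\medskip\noindent{\it Step 2: an integral.} Put $\Psi(x)=\Phi(x-b)$. Then
$$
\Psi(x+a)=(1-X(x))\,\Psi(x),\qquad \Psi(x+b)=(1-Y(x))\,\Psi(x).
$$
Fix $v\in\XX\setminus(\Z a+\Z b)$ with $w(v)$ real and negative. The poles of
$$
K_u(x)=\frac{\Psi(x+v)}{\Psi(x+a+b)}\,B(x,u)
$$
form the disjoint sets $-v-\PP$ and $\PP$. Let $\CC$ consist of $c$ upward directed curves, one in each component and vertical at infinity. We require that $\CC$ avoid $\DD$ and leave $-v-\PP$ on the left and $\PP$ on the right.

The integral $J(u)=\int_\CC K_u\,dw$ converges and is holomorphic for $0<\mathrm{Re}\,w(u)<\eta+1-w(v)$. We claim that
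\be
J(u)=c\,\frac{\Psi(u)\Psi(v)}{\Psi(u+v)}.
\label{int}
\ee
The function $g(x)=(1-X(x+v))K_u(x)$ has poles only at $-v-a-\PP$ and $\PP$. Both $\CC$ and $\CC-a$ separate these sets, so $g(x)$ and $g(x-a)$ have the same integral over $\CC$. Since $X(u)\,g(x-a)=(1-X(x))K_u(x)$, we get
$$
(1-X(u+v))\,J(u+a)=(1-X(u))\,J(u)
$$
whenever both integrals converge. The same holds with $b$, $Y$ in place of $a$, $X$.

The strip of convergence is wider than $\eta+1$. Hence $J(u)\Psi(u+v)/\Psi(u)$ extends to a meromorphic function on $\XX$ with periods $a$ and $b$. The group $\Z a+\Z b$ meets every component, and it meets the component of zero in a dense subgroup of the real axis. So this function is constant.

To find the constant, let $u\to0$ in the component of zero, with $s=w(u)>0$. By (\ref{Bw}), the upper ends of the $c$ curves give $J(u)\sim-c^2\eta/(2\pi is)$. On the other hand,
$$
\Psi(u)=\frac{\Phi(u)}{1-Y(u)}\sim-\frac{c\eta}{2\pi is}.
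$$
This proves (\ref{int}).

\medskip\noindent{\it Step 3: residues.} If $v=0$ and $u\ne0$ in $G$, both sides of (\ref{pent}) equal $\eta-1$. So let $v\ne0$. Since $w(d)>0$, we can lift $u$ and $v$ to $\DD$ so that $w(u)>0$ and $w(u+v)<0$. For these lifts
$$
\Phi(u)=E(u),\qquad\Phi(v)=E(v),\qquad\Phi(u+v)=E^-(u+v).
$$
Consider the functions
$$
L(x)=\frac{\Phi(x+v)}{\Phi(x)}\,B(x,u),\qquad f(x)=\frac{L(x)}{1-B(x,d)}=\frac{L(x)\,Y(x)}{Y(x)-X(x)}.
$$
The function $f$ decays exponentially at both ends of every vertical strip. Put $\nu=X(v)=Y(v)$. Since $B(d,u)=B(d,d)=1$, the relations (\ref{ab}) give
\begin{align*}
f(x+d)-f(x)&=f(x)\left(\frac{(1-\nu X)(1-Y)}{(1-\nu Y)(1-X)}-1\right)\\
&=\frac{(\nu-1)\,L(x)\,Y}{(1-\nu Y)(1-X)}=(\nu-1)\,K_{u+b}(x),
\end{align*}
where $X=X(x)$ and $Y=Y(x)$. By (\ref{int}),
\be
\int_{\CC+d}f\,dw-\int_\CC f\,dw=-c\,\frac{\Phi(u)\Phi(v)}{\Phi(u+v)}.
\label{diff}
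\ee

Let $\chi(x)=1$ if $x$ lies to the right of $\CC$, and $\chi(x)=0$ otherwise. The left side of (\ref{diff}) equals
$$
2\pi i\sum_x\bigl(\chi(x)-\chi(x-d)\bigr)\,\mathrm{Res}_x\,f\,dw.
$$
The poles of $L$ lie in $-v-b-\PP$ and $a+\PP$. There $\chi(x)=\chi(x-d)$, so they do not contribute. The other poles of $f$ are the points $x\in\DD$. By (\ref{Bw}), the residue at such a point is $-c\eta L(x)/(2\pi i(\eta-1))$.

The weights $\chi(x)-\chi(x-d)$ add up to 1 on each coset of $\Z d$ in $\DD$. The function $L$ is constant on each coset, with two exceptions.
\begin{itemize}
\item On $\Z d$ it is constant for $kd$ with $k\le0$, and again for $k\ge1$. The first part has total weight $\chi(0)=1$. So this coset contributes $L(0)=E(v)/E^-(0)$.
\item On $-v+\Z d$ the part with $k\le0$ has total weight $\chi(-v)=0$. So this coset contributes $L(d-v)=B(-v,u)\,E(0)/E^-(-v)$.
\end{itemize}
Thus the left side of (\ref{diff}) is $-c\eta/(\eta-1)$ times the left side of (\ref{pent}). Proposition \ref{pr} is proved.

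\medskip\noindent{\it Step 4: the Hecke and braid relations.} For $p,v\in P$ put
$$
\Sigma(p,v)=\sum_{x\in P}h(x,p)\,\frac{E(x+v)}{E^-(x)}.
$$
Average (\ref{pent}) over all $u\in G$ with $(\sigma-1)u=p$. This restricts the sum on the left to $x\in P$. So for $(p,v)\ne(0,0)$ we obtain
\be
\Sigma(p,v)=(1-\eta^{-1})\,E(v)\mathop{\rm mean}_{(\sigma-1)u=p}\ \frac{E(u)}{E^-(u+v)}.
\label{mean}
\ee
We draw two conclusions:
\begin{gather}
\Sigma(v,v)=(1-\eta^{-1})E(v)\quad(v\ne0),\qquad \Sigma(0,0)=N^2+\eta-1,\label{c1}\\
E(v')\,\Sigma(v-v',v)=E(v)\,\Sigma\bigl(\sigma(v-v'),v'\bigr)\qquad(v,v'\in P).\label{c2}
\end{gather}
The first formula in (\ref{c1}) holds because $u+v=\sigma u\ne0$ in (\ref{mean}), and the second follows from the definition. Formula (\ref{c2}) is trivial for $v=v'=0$. Otherwise the substitution $u\mapsto\sigma u$ matches the two means term by term. Indeed, if $(\sigma-1)u=v-v'$, then $E(\sigma u)=E(u)$ and $\sigma u+v'=u+v$.

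From (\ref{hij}) and (\ref{R}) one checks on basis vectors that
\begin{align*}
W(p)W(p')&=h(p',p)^{-1}\,W(p+p'),\\
W_1(p)W_2(p')&=h(p,p')^{-1}\,W_2(p')W_1(p).
\end{align*}
In particular,
$$
W(x+v)W(x)^{-1}=h(x,v)W(v),\qquad W(x)^{-1}W(x+v)=h(v,x)W(v),
$$
and $W(x)^{-1}=\Gamma(x)W(-x)$ by (\ref{h}). By the first claim of Proposition \ref{pr}, the operator $T=Nq^rR$ has two expansions:
$$
T=\sum_{x\in P}E(x)\,W(x)=\eta\sum_{x\in P}\frac{W(x)^{-1}}{E^-(x)}.
$$
Multiplying the first by the second and using (\ref{c1}), we get
$$
T^2=\eta\sum_{v\in P}\Sigma(v,v)\,W(v)=(\eta-1)\,T+\eta N^2I.
$$
Since $\eta=q^{2r}$ and $\eta-1=Nq^r(q-q^{-1})$, this is the Hecke relation for $R$.

Next we use the second expansion for the last factor of $T_1T_2T_1$ and for the first factor of $T_2T_1T_2$. Since $h(v'-v,x)=h(x,\sigma(v-v'))$, we find
\begin{align*}
T_1T_2T_1&=\eta\sum_{v,v'\in P}E(v')\,\Sigma(v-v',v)\,W_1(v)W_2(v'),\\
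T_2T_1T_2&=\eta\sum_{v,v'\in P}E(v)\,\Sigma\bigl(\sigma(v-v'),v'\bigr)\,W_1(v)W_2(v').
\end{align*}
The braid relation now follows from (\ref{c2}).

\medskip\noindent{\it Step 5: traces and rank.} For $m=(i,j)\in(\Z/N)^2$ define $D(m)e_k=\zeta^{jk}e_{k+i}$. These operators form a basis of $\End\,V$ and are traceless for $m\ne0$. By (\ref{R}),
\be
R=\sum_m\rho(m)\,D(m)\ot D(\gamma m),\qquad\gamma=\mathrm{diag}(-1,-\de^{-1}),
\label{pauli}
\ee
where all $\rho(m)$ are nonzero and $\rho(0)=q^r/N$. Hence $R$ is skew-invertible and satisfies (\ref{kac}).

Taking the trace of (\ref{skew}) over the last factor, we obtain
$$
\Tr_{(k)}A^{(k)}=\frac{q^{k-1}N-(k-1)_q\,q^r}{k_q}\,A^{(k-1)}=\frac{(r-k+1)_q}{k_q}\,A^{(k-1)}.
$$
So the idempotents $A^{(r)}$ and $A^{(r+1)}$ have traces 1 and 0. Thus $R$ has rank $r$.

It remains to exhibit admissible pairs. Take $t=s^2+2$, where $s>0$ is even and coprime to $r$. The polynomial $N(t)$ takes the value $r$ at $t=2$ and the value $\pm1$ at $t=-2$. Hence $N$ is coprime to $t^2-4=s^2(s^2+4)$. In particular, $N$ is odd.

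Here $q-q^{-1}=s$, so $q$ and $-q^{-1}$ are conjugate quadratic integers. As $r$ is odd, $q^r+q^{-r}=n\sqrt{s^2+4}$ with $n\in\Z$. Therefore $(s^2+4)n^2=s^2N^2+4$. It follows that $t^2-4\equiv(2s/n)^2\pmod N$, and we can take $\de=t/2+s/n$. This completes the proof of Theorem \ref{th:1}.

\section{Proof of Theorem \ref{th:2}}

(i) Let $R(V\ot U)\subset U\ot V$. Then also $R^{-1}(U\ot V)\subset V\ot U$, since the dimensions agree. Let $\pi$ be a projection of $V$ onto $U$. By (\ref{kac}) and the Hecke relation, $\Tr_{(2)}R^{-1}=q^{-r}I$. Hence
\begin{align*}
q^r\dim U&=\Tr\bigl(R\,(I\ot\pi)\bigr)=\Tr\bigl(R\,(\pi\ot\pi)\bigr),\\
q^{-r}\dim U&=\Tr\bigl(R^{-1}(\pi\ot I)\bigr)=\Tr\bigl(R^{-1}(\pi\ot\pi)\bigr).
\end{align*}
Subtracting, we get $(q^r-q^{-r})\dim U=(q-q^{-1})(\dim U)^2$. So $\dim U$ is $0$ or $N$. The other inclusion is treated symmetrically.

(ii) We first show that the equation
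\be
[H\ot I+I\ot H,\,R]=0,\qquad H\in\End\,V,
\label{der}
\ee
has only scalar solutions. The product $D(n)D(m)$ is a root of unity times $D(n+m)$. Also $D(n)D(m)=\Omega(n,m)D(m)D(n)$, where $\Omega$ is a nondegenerate alternating bicharacter with $\Omega(\gamma n,\gamma m)=\Omega(n,m)^{1/\de}$. The exponent $1/\de$ is taken modulo $N$.

Write $H=\sum_m\alpha(m)D(m)$ and use (\ref{pauli}). The coefficient of $D(n+m)\ot D(\gamma n)$ in (\ref{der}) is a sum of two terms. Comparing their absolute values, we find
$$
|\alpha(m)\rho(n)|\,|1-\xi|=|\alpha(-\gamma m)\rho(n+m)|\,|1-\xi^{1/\de}|,\qquad\xi=\Omega(n,m).
$$
Let $m$ have order $l>1$. Multiply these equalities over all $n$ in a coset of $\Z m$. The factors $\rho$ cancel, and we are left with
$$
|\alpha(m)|\,|1-\xi|=|\alpha(-\gamma m)|\,|1-\xi^{1/\de}|
$$
for every $l$-th root of unity $\xi$. The product over $\xi\ne1$ gives $|\alpha(m)|=|\alpha(-\gamma m)|$. If $\alpha(m)\ne0$, then $|1-\xi|=|1-\xi^{1/\de}|$ for all such $\xi$, so $\de\equiv\pm1\pmod l$. This is impossible, since $\de^2-1$ is invertible modulo $N$. Thus $H$ is scalar.

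Now let $(R',q')$ be close to $(R,q)$. Then $R'$ is skew-invertible, and its matrix $C'$ is close to $q^{-r}I$. By semicontinuity of rank, (\ref{der}) with $R'$ in place of $R$ still has only scalar solutions. Every skew-invertible solution of the braid relation commutes with the tensor square of its quantum trace matrix (see \cite{GPS2}). Hence $\log(q^rC')$ solves (\ref{der}) for $R'$. So $C'$ is scalar, and $\Tr_{(2)}R'=\lambda I$ for some $\lambda$.

The traces of the idempotents $A^{(1)},\dots,A^{(r+1)}$ are integers, so they are the same for $R'$ and $R$. Computing them as in Step 5, we obtain $\lambda=q'^{\,r}N/r_{q'}$ from $A^{(r+1)}=0$, and then
$$
\Tr\,A^{(2)}=\frac{N(q'N-\lambda)}{2_{q'}}=\frac{N^2\,(r-1)_{q'}}{2_{q'}\,r_{q'}}.
$$
The right side is a nonconstant rational function of $q'$. Therefore $q'=q$ if $q'$ is close enough to $q$. Theorem \ref{th:2} is proved.

\section{Some aspects of the unitary case}

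In this section $r=3$ and $(3,t)$ is admissible. Thus $N=3_q$ is coprime to 3 and $\de^2+\de+1\equiv0\pmod N$. We put $\kappa=2_q^{-2}=1/(N+1)$.

\begin{definition}\rm
A unit vector $F\in\C^{\Z/N}$ is {\it fiducial} if $|\langle F,D(m)F\rangle|^2=\kappa$ for all $m\ne0$.
\end{definition}

The vectors $D(m)F$ then span $N^2$ equiangular lines, a configuration known as a SIC \cite{Z,Ap}.

Let $F$ be any unit vector with $F(\de x)=F(x)$. Define a tensor $\tau\in V^{\ot3}$ by
$$
\tau_{ijk}=F(i+\de j+\de^2k)\quad\mbox{if }\ i+j+k=0,\qquad\tau_{ijk}=0\quad\mbox{otherwise}.
$$
It is invariant under cyclic permutations of the indices. Since $1-\de$ is invertible modulo $N$, the vectors $\psi_k=\sum_{i,j}\tau_{ijk}\,e_i\ot e_j$ are orthonormal. Let $\Pi$ be the orthogonal projection onto their span.

\begin{theorem}\label{th:sic}
The self-adjoint operator $R=qI-2_q\Pi$ is a Hecke symmetry if and only if $F$ is fiducial. In this case $R$ has rank $3$ and satisfies {\rm(\ref{kac})}, and $SU_q(3)$ is monoidally equivalent to a compact quantum group of Kac type with a fundamental representation of dimension $N$.
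\end{theorem}

\noindent{\it Proof.} The Hecke relation holds for any projection $\Pi$. The braid relation is equivalent to
\be
\Pi_1\Pi_2\Pi_1-\kappa\Pi_1=\Pi_2\Pi_1\Pi_2-\kappa\Pi_2.
\label{PPP}
\ee
The images of $\Pi_1$ and $\Pi_2$ have the orthonormal bases $\psi_c\ot e_k$ and $e_i\ot\psi_{c'}$. The scalar product of two such vectors vanishes unless $k-c=i-c'$. Denote this common value by $s$ and put $j=-i-c$. Using $F(\de x)=F(x)$, we find that the scalar product is
$$
\overline{\tau_{ijc}}\,\tau_{jkc'}=\overline{F(y)}\,F\bigl(y+(\de^2-1)s\bigr),\qquad y=(1-\de)(i-\de c).
$$
For fixed $s$ this matrix in $(c,i)$ becomes circulant after a relabeling of rows and columns. Its singular values are therefore the absolute values of the Fourier coefficients of $y\mapsto\overline{F(y)}F(y+(\de^2-1)s)$.

Hence the eigenvalues of $\Pi_1\Pi_2\Pi_1$ on $\mathrm{Im}\,\Pi_1$ are the $N^2$ numbers $|\langle F,D(m)F\rangle|^2$. The same holds with $\Pi_1$ and $\Pi_2$ interchanged. The sum of these numbers is $N$.

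If (\ref{PPP}) holds, an eigenvector with eigenvalue different from $\kappa$ lies in both images, so its eigenvalue is 1. As the sum is $N$, exactly one eigenvalue equals 1. Thus $F$ is fiducial.

Conversely, let $F$ be fiducial. By cyclic invariance, $\tau$ lies in both images, and $\|\tau\|^2=N$. Since $(1-\kappa)/N=\kappa$, we get
\be
\Pi_1\Pi_2\Pi_1=\kappa\,(\Pi_1+\tau\tau^*),\qquad\Pi_2\Pi_1\Pi_2=\kappa\,(\Pi_2+\tau\tau^*).
\label{sq}
\ee
This gives (\ref{PPP}). Both partial traces of $\Pi$ equal $I$, which gives (\ref{kac}). The rank is then computed as in Step 5.

For the last claim we use Kuperberg's theorem \cite{K}. It presents the category of tensor products of the two fundamental $U_q(sl_3)$-modules as a pivotal category. The generators are two cyclically invariant trivalent vertices, a source and a sink. After a change of sign of one vertex, the relations are as follows: a circle equals $3_q$, a bigon equals $2_q$ times a strand, and a square equals the sum of its two resolutions. In the representation category of $SU_q(3)$, with standard solutions of the conjugate equations, the two vertices can be rescaled to be adjoint to each other.

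Send the strand to $V$ with its usual duality, and the vertices to $\sqrt{2_q}\,\tau$ and its adjoint. The circle relation is $N=3_q$. The bigon relation is the orthonormality of the $\psi_k$. The square relation is (\ref{sq}). We thus obtain a unitary fiber functor, and by \cite{BDV} a compact quantum group monoidally equivalent to $SU_q(3)$. The dimension $N$ of its fundamental representation equals the quantum dimension $3_q$, so it is of Kac type. Theorem \ref{th:sic} is proved.

\medskip\noindent{\it Proof of Theorem \ref{th:3}.} Take $N=7$ and $\de=2$, so that $q=1+\sqrt2$. A real fiducial vector in this dimension was found by Appleby \cite{Ap}. For completeness we verify that, after normalization,
$$
F=(a,b,b,c,b,c,c),\qquad a=1-\sqrt2,\quad b+c=1,\quad bc=a^2,
$$
is fiducial. The numbers $b$ and $c$ are real, since $1-4a^2=8\sqrt2-11>0$. Clearly $F(2x)=F(x)$. Put
$$
S(i,j)=\sum_xF(x)F(x+i)F(x+j)F(x+i+j).
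$$
By the Fourier transform, $F/\|F\|$ is fiducial if and only if $S(i,j)=0$ for $i,j\ne0$ and $8S(0,j)=\|F\|^4$ for $j\ne0$. Here the value of $S(0,0)$ is determined by $\sum_jS(0,j)=\|F\|^4$.

The function $S$ does not change when we swap its arguments, change the sign of either, or double both. So three conditions suffice. They hold because $a^2-2a-1=0$:
\begin{align*}
S(1,2)&=a^2(2a+1-a^2)=0,\\
S(1,1)&=a(a-1)(a^2-2a-1)=0,\\
8S(0,1)-\|F\|^4&=-(a^2-2a-1)(a^2+2a-1)=0.
\end{align*}
Theorem \ref{th:sic} now gives the first two claims.

The dual of $SU_q(3)$ has central property (T) \cite{Ar}. This property is invariant under monoidal equivalence, and for quantum groups of Kac type it is equivalent to property (T) of the dual \cite{Ar,PV}. Theorem \ref{th:3} is proved.

\medskip
Two limitations should be noted. We have no examples of even rank $r\ge4$. We also do not claim that the symmetries (\ref{R}) are self-adjoint for some scalar product, so Theorem \ref{th:1} does not give infinitely many compact quantum groups. By Theorem \ref{th:sic}, these would follow from Zauner's conjecture \cite{Z} in its strong form, which predicts a $\de$-invariant fiducial vector in every prime dimension $N\equiv1\pmod3$.

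We end with a comparison to the closest earlier work. Representations of braid groups in chains of Weyl operators go back to the Gaussian representations of \cite{GJ}, and the derivation of a braid relation from the pentagon identity goes back to \cite{FV}. The dimensions $N=r_q$ and special values of the quantum dilogarithm appear in the approach to SICs of Appleby, Flammia and Kopp \cite{AFK}. Our quadratic relation for $T$ is of the same type as the twisted convolution identity conjectured there. The new step is that such values, and SICs themselves, produce Hecke symmetries. Nonstandard fiber functors for $SL_n$ were built from triangle presentations by Jones \cite{J}, but only in positive characteristic. Discrete quantum groups with property (T) were built from triangle presentations by Vaes and Valvekens \cite{VV}. The one in Theorem \ref{th:3} comes instead from equiangular lines, and its compact dual has exactly the representation category of $SU_q(3)$.

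\end{document}
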